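# Surface groups and right-angled groups act properly on products of trivalent trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a right-angled Artin or Coxeter group whose defining graph has chromatic number $\chi$ acts on a product of $\chi$ trivalent trees with quasi-isometrically embedded orbits. Consequently every virtually special group acts properly on a finite product of trivalent trees, and every closed orientable hyperbolic surface group acts freely on a product of two. This answers a question of Fisher, Larsen, Spatzier and Stover, and questions of Button.

## 1. Introduction

Many groups act properly on finite products of trees or quasi-trees. Local finiteness of the factors is a serious restriction. For example, mapping class groups act properly on finite products of quasi-trees [BBF], but Button showed that in genus at least 3 these cannot be locally finite [B2].

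Fisher, Larsen, Spatzier and Stover asked whether a closed hyperbolic surface group acts freely on a finite product of bounded valence trees [FLSS]. Button asked whether every right-angled Artin group acts properly on such a product, and gave evidence for a negative answer [B1]. No hyperbolic group other than the virtually free groups was known to have such an action; see [B3] and the recent papers [B4, CW].

The best previous results are of three kinds.

* **Actions without local finiteness.** Coxeter groups and virtually special groups act properly on finite products of trees of infinite valence [DJ, B1].
* **Embeddings without equivariance.** Hyperbolic groups embed quasi-isometrically in finite products of binary trees [BDS]. For a defining graph of chromatic number $\chi$, a product of $\chi$ such trees suffices for hyperbolic right-angled Coxeter groups [DS] and, by a theorem of Rull, for right-angled Artin groups (see [Q, §4]).
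* **Representations.** A faithful representation of a surface group in $\mathrm{SL}_2$ over a global function field would give the required action. Faithful two-dimensional representations in positive characteristic are known in transcendence degree two [FLSS, B4].

Write $T_3$ for the trivalent tree. Actions are by automorphisms, edge inversions are allowed, and products carry the $\ell^1$ metric.

**Theorem A.** *Let $G$ be the right-angled Artin or Coxeter group of a finite graph with chromatic number $\chi$, with its standard word length. For every $\varepsilon>0$ there are a factor-preserving action of $G$ on $(T_3)^\chi$, a point $x$ and a constant $K>0$ such that*
$$(1-\varepsilon)K|g|\le d(x,gx)\le K|g|\qquad\text{for all }g\in G.$$

**Corollary B.** *The fundamental group of a closed orientable surface of genus at least 2 acts freely on $T_3\times T_3$, preserving the factors, with quasi-isometrically embedded orbits.*

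Both the number of trees and their valence in Corollary B are the smallest possible.

Call a group *virtually special* if a finite index subgroup embeds in a finitely generated right-angled Artin group.

**Corollary C.** *Every virtually special group acts properly on a finite product of trivalent trees. If the group is virtually the fundamental group of a compact special cube complex, the orbit maps can be taken to be quasi-isometric embeddings.*

The first assertion covers all finitely generated Coxeter groups [HW2]. By Agol's theorem [Ag], the second covers all hyperbolic groups acting properly and cocompactly on CAT(0) cube complexes. These include the fundamental groups of closed hyperbolic 3-manifolds. All these groups therefore belong to the class $\mathcal M_0$ of [B2].

### Reduction to one tree

Let $W$ be a right-angled Coxeter group with standard generating set $S$, and put $r=|S|$. For $v\in S$ let $N(v)$ be the set of generators that do **not** commute with $v$. Call a word in $S$ *reduced* if between any two occurrences of a letter $v$ there is a letter of $N(v)$. Geodesic words are reduced.

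Fix a set $I\subseteq S$ of pairwise non-commuting generators. Let $|w|_I$ be the number of letters of $w$ that lie in $I$.

**Theorem D.** *For every $\varepsilon>0$ there are an action of $W$ on $T_3$, a point $*$ and a constant $K>0$ such that every reduced word $w$ satisfies*
$$K\big(|w|_I-\varepsilon|w|\big)\le d(*,w*)\le K|w|_I .$$
*One can take $K$ to be any sufficiently large multiple of $2r$.*

*Proof of Theorem A.* For a Coxeter group, apply Theorem D to each colour class, with $\varepsilon/\chi$ and a common $K$, and add the inequalities.

For an Artin group, replace each vertex $v$ of the defining graph by two non-adjacent vertices $v',v''$, each joined to both copies of every neighbour of $v$. The chromatic number is unchanged, and $v\mapsto v'v''$ defines a homomorphism to the Coxeter group of the new graph. In a geodesic Artin word, occurrences of $v$ and $v^{-1}$ are separated by a letter not commuting with $v$. So the substitution $v\mapsto v'v''$, $v^{-1}\mapsto v''v'$ gives a reduced word of twice the length, and the same inequalities apply. ∎

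*Proof of Corollary B.* The reflection group of a right-angled hyperbolic hexagon has $\chi=2$. Map it onto $(\mathbb Z/2)^2$ by sending the two colour classes to the two generators. The kernel is torsion free, preserves orientation and has Euler characteristic $-2$, so it is the genus 2 surface group. This group contains those of all higher genera with finite index. A proper action of a torsion free group is free. ∎

*Proof of Corollary C.* Restrict the action of Theorem A to the finite index subgroup, and then induce. Induction from a subgroup of index $i$ turns an action on $X$ into an action on $X^i$. It preserves properness and quasi-isometric embedding of orbits. The fundamental group of a compact special cube complex virtually embeds as an undistorted subgroup of a right-angled Artin group, by a local isometry to a Salvetti complex [HW1]. ∎

### Method

The proof of Theorem D is self-contained. We first let $W$ act on a rooted tree by a random nonlinear analogue of the Tits representation: the generator $v$ changes the $v$-coordinate by a random function of the coordinates in $N(v)$. We then bend this action so that each generator in $I$ moves the root a large distance $k$.

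It remains to bound the backtracking in the path traced by a reduced word. A union bound over words fails, because a word can repeat one unlikely cancellation many times. We show instead that a cancellation at scale $m$ which is not built from many smaller ones has probability exponentially small in $m$, even after the smaller scales have been fixed (§§4–5). A generating function then controls all words and all scales together (§6).

Exposing the trajectory of a word under random tree automorphisms level by level is an idea used in [AV, GHSSV]. The induction on scales is in the spirit of renormalisation arguments in percolation.

## 2. The action

### Symbols

Let $D=\mathbb F_2^S$, with basis $(e_v)_{v\in S}$. Let $\Omega$ be the set of sequences $(d_0,\dots,d_p)$ with $p\ge0$, $d_0\in D$ and $d_1,\dots,d_p\in D\setminus\{0\}$. We identify $d\in D$ with $(d)\in\Omega$. Denote the empty sequence by $\infty$ and put $\hat\Omega=\Omega\cup\{\infty\}$. Elements of $\hat\Omega$ are called *symbols*.

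The *value* $\bar\omega\in D$ of a symbol is the sum of its terms, so $\infty$ has value $0$. For $e\in D$ and $\omega\in\Omega$, define $\omega+e$ by adding $e$ to $d_0$. Put $\infty+e=\infty$.

Let $\theta$ be the involution of $\hat\Omega$ that exchanges $\xi$ and $(0,\xi)$ for every sequence $\xi$ of nonzero vectors, including the empty one. For $s\in I$ put $\theta_s(\omega)=\theta(\omega+e_s)+e_s$. Then $\theta_s$ is an involution, it exchanges $\infty$ and $e_s$, and it changes values only in the $s$-coordinate. The finer structure of symbols matters only in Lemma 2.1.

### An auxiliary tree

Let $T$ be the rooted tree whose vertices are the strings $x=\omega_1\cdots\omega_\ell$ with $\omega_1\in\hat\Omega$ and $\omega_2,\dots,\omega_\ell\in\Omega$. Its root $o$ is the empty string, and $|x|=\ell=d_T(o,x)$. Write $\Omega^*$ for the set of vertices not beginning with $\infty$.

Let $\mathrm{pr}_v:D\to\mathbb F_2^{N(v)}$ be the coordinate projection. The *$v$-key* $\kappa_v(x)$ is the string of *digits*
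$$\mathrm{pr}_v(\bar\omega_1)\cdots\mathrm{pr}_v(\bar\omega_\ell)$$
with its initial zeros deleted. A key remembers its type $v$, so keys of different types are distinct. There are finitely many keys of each length.

Let $\sigma$ be a function from keys to $\mathbb F_2$ that vanishes on the empty keys. Define automorphisms of $T$ as follows.

* For $v\in S$, $\phi_v$ replaces every symbol $\omega_i$ by $\omega_i+\sigma\big(\kappa_v(\omega_1\cdots\omega_{i-1})\big)e_v$.
* For $s\in I$, $\iota_s$ fixes $o$ and applies $\theta_s$ to the first symbol of any other vertex.
* The map $f$ exchanges $x$ and $\infty x$ for every $x\in\Omega^*$.

Note that $\phi_v$ never changes the first symbol.

If $u\notin N(v)$, then $\phi_u$ preserves $v$-keys. Hence each $\phi_v$ squares to the identity, and $\phi_u,\phi_v$ commute whenever $u,v$ do. Since $\kappa_v(\infty x)=\kappa_v(x)$, the involution $f$ commutes with every $\phi_v$. If $s\notin N(v)$, then the involution $\iota_s$ preserves $v$-keys, and so commutes with $\phi_v$.

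Fix an integer $k\geq1$. Put $\tau_s=\iota_sf$ and
$$\rho(s)=\tau_s^k\iota_s\phi_s\quad(s\in I),\qquad\quad \rho(v)=\phi_v\quad(v\notin I).$$
The element $\tau_s^k\iota_s$ is an involution commuting with $\phi_s$. A pair of distinct commuting generators contains at most one element of $I$. Therefore $\rho$ defines an action of $W$ on $T$.

### Passing to a trivalent tree

**Lemma 2.1.** *There are an action of $W$ on $T_3$ and a point $*$ such that, for every word $w$,*
$$2r\big(d_T(o,\rho(w)o)-1\big)\le d(*,w*)\le 2r(k+1)|w|_I .$$

*Proof.* Let $\Delta$ be the tree with vertex set $\hat\Omega$ in which each sequence is joined to its one-term extensions. Label the half-edge from $\omega$ towards $(\omega,d)$ by $d$, and the opposite half-edge by $0$. The labels at each vertex are in bijection with $D$. Let $\mathcal A$ be the group of automorphisms of $\Delta$ that transform the labels at each vertex by a translation of $D$. It contains $\theta$ and the maps $\omega\mapsto\omega+e$.

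Identify $D$ with $\{0,1\}^r$. Replace each vertex of $\Delta$ by the rooted tree of binary strings of length less than $r$. Attach the half-edge labelled $d$ at the string formed by the first $r-1$ coordinates of $d$. Translations of $D$ act on this binary tree, so $\mathcal A$ acts on the resulting tree $\tilde\Delta$. The roots of the binary trees are indexed by $\hat\Omega$ and have valence 2. All other vertices have valence 3. Distinct roots are at distance at least $2r-1$, with equality for neighbours in $\Delta$.

Next label the half-edge of $T$ from $x$ towards $x\omega$ by $\omega$, and the opposite half-edge by $\infty$. The labels at each vertex are in bijection with $\hat\Omega$. Replace each vertex of $T$ by a copy of $\tilde\Delta$, attaching each half-edge at the corresponding root. The result is $T_3$. Each of $\phi_v,\iota_s,f$ transforms the labels at every vertex of $T$ by an element of $\mathcal A$. So the group they generate acts on $T_3$.

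Let $*$ be the midpoint of the edge of $T_3$ coming from the edge $[o,\infty]$ of $T$. It is fixed by $f$ and all $\phi_v$, and $\iota_s$ moves it a distance $2r$. This gives the upper bound. The segment $[*,w*]$ contains the midpoints of all edges coming from $[o,\rho(w)o]$, and these are at least $2r$ apart. This gives the lower bound. ∎

The rest of the paper proves the following estimate.

**Proposition 2.2.** *For every $\varepsilon>0$ and every sufficiently large $k$, there is a function $\sigma$ such that every reduced word $w$ satisfies*
$$d_T(o,\rho(w)o)\ge k\big(|w|_I-\varepsilon|w|\big).$$

Together with Lemma 2.1, this gives the inequalities of Theorem D with $K=2r(k+1)$ and with $\varepsilon+2/(k+1)$ in place of $\varepsilon$. So it implies Theorem D.

## 3. Programs and excursions

For $v\notin I$ put $\iota_v=\tau_v=\mathrm{id}$. For each $v\in S$ introduce two formal *moves*: $\mathsf a_v$, acting as $\iota_v\phi_v$, and $\mathsf b_v$, acting as $\tau_v$. The *block* of $v$ consists of $\mathsf a_v$ followed by $k$ copies of $\mathsf b_v$. The *expansion* of a word replaces each letter by its block.

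A *program* is a contiguous subsequence $\pi$ of the expansion of a reduced word. Its length is denoted $|\pi|$. Moves are applied in the order listed. Let $g_t$ be the composite of the first $t$ moves, and put
$$H(t)=|g_to|=d_T(o,g_t^{-1}o).$$
For the expansion of $w$, the final composite is $\rho(w)^{-1}$. So the final value of $H$ is $d_T(o,\rho(w)o)$.

For $s\in I$ and $x\in\Omega^*$ we have
$$\tau_s(x)=e_sx,\qquad \tau_s(\infty x)=\iota_s(x).\tag{1}$$
Thus a move $\mathsf b_s$ with $s\in I$ is either an *up-step* or a *down-step*, changing $H$ by $+1$ or $-1$. Other moves leave $H$ unchanged. A *peak* is an up-step for which the next move changing $H$ exists and is a down-step.

**Lemma 3.1.** *A peak is the last move of its block. Between a peak and the next down-step, some move $\mathsf a_v$ is applied to a vertex $x=g_to$ whose $v$-key has length $|x|$.*

*Proof.* After an up-step $\mathsf b_s$ the first symbol is $e_s$, so any further moves in that block are up-steps. This proves the first claim.

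The down-step following the peak is the first $\mathsf b_{s'}$ of the next block with $s'\in I$. The maps $\phi_v$ preserve the first symbol, so by (1) we must have $\theta_{s'}(e_s)=\infty$. Hence $s'=s$.

As the word is reduced, a block of some $v\in N(s)$ lies between these two blocks. Its move $\mathsf a_v$ is applied to a vertex beginning with $e_s$. Since $\mathrm{pr}_v(e_s)\neq0$, no digit is deleted in forming the key. ∎

A *mountain* is a time interval $[p,q]$ with $q\ge p+2$ and $H(p)=H(q)<H(t)$ for all $p<t<q$. Its *height* is $\max_{[p,q]}H-H(p)$. Distinct mountains of equal height have disjoint interiors. A mountain contains mountains of all smaller positive heights. Every down-step ends exactly one mountain.

A program is an *excursion* if its whole time interval is a mountain. The sequence $g_t^{-1}o$ is a walk in the tree $T$ with steps of length at most one. On a mountain $[p,q]$ this walk stays among the descendants of $g_p^{-1}o$, and so
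$$|g_tg_p^{-1}o|=H(t)-H(p)\qquad(p\le t\le q).\tag{2}$$
In particular, the subprogram on a mountain is an excursion of the same height.

### The return map of an excursion

Let $\pi$ be an excursion whose $\mathsf a$-moves are $\mathsf a_{v_1},\dots,\mathsf a_{v_n}$, in this order. The word $v_1\cdots v_n$ is reduced. Run $\pi$ on a vertex $y=\omega_0\cdots\omega_{M-1}\in\Omega^M$, and write $\bar y=(\alpha_0,\dots,\alpha_{M-1})\in D^M$ for its string of values.

The first move sends $y$ to $(g_1o)y$, and $g_to\neq o$ for $0<t<|\pi|$. It follows from (1) that, at these times, $g_ty$ consists of $g_to$ followed by $M$ further symbols. These symbols are altered only by the maps $\phi_v$.

For $0\le j\le M$, let $X_i^j$ be the $v_i$-key of the image of $\omega_0\cdots\omega_{j-1}$ just before the $i$th $\mathsf a$-move. For $j=0$ this is the key of the image of $o$. For $j<M$, the symbol descended from $\omega_j$ has at that moment the value
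$$d_i^j=\alpha_j+\sum_{p<i}\sigma(X_p^j)\,e_{v_p}.\tag{3}$$
Moreover,
$$X_i^{j+1}\text{ is }X_i^j\text{ followed by the digit }\mathrm{pr}_{v_i}(d_i^j),\text{ with initial zeros deleted.}\tag{4}$$
So all these quantities depend on $y$ only through $\alpha=\bar y$. Using (3) also for $i=n+1$, define
$$F_\pi(\alpha)=(d_{n+1}^0,\dots,d_{n+1}^{M-1}).$$
Just before the last move of $\pi$, the image of $y$ is $\infty y'$, where $\overline{y'}=F_\pi(\bar y)$.

## 4. A parity lemma

The random bits in (3) may cancel in pairs. The next lemma will show that this cannot persist for long. It is purely combinatorial.

Fix a reduced word $v_1\cdots v_n$, and call $v_i$ the *type* of the index $i$. A *class system* is a family of disjoint nonempty subsets of $[1,n]$, called classes, each consisting of indices of one type. It need not cover $[1,n]$. For a class $Y$ of type $u$ and for $v\in N(u)$, put
$$Y^v=\{i:\ v_i=v\text{ and }|Y\cap[1,i]|\text{ is odd}\}.$$

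**Lemma 4.1.** *Let $\ell$ be an integer with $2^\ell>n$. Put $L=(r+1)\ell+1$ and $R=(r\ell+2)L$. Let $\mathcal C_0,\dots,\mathcal C_R$ be class systems with $\mathcal C_0\ne\emptyset$. Suppose that for every $t<R$ and every $Y\in\mathcal C_t$, of type $u$ say:*

*(a) $Y$ is a union of classes of $\mathcal C_{t+1}$;*

*(b) for every $v\in N(u)$, the set $Y^v$ is a possibly empty union of classes of $\mathcal C_{t+1}$.*

*Then $\mathcal C_R$ contains a singleton.*

*Proof.* Say that an index is *covered* at time $t$ if it lies in a class of $\mathcal C_t$. Say that two indices are *$t$-equivalent* if they lie in the same such class.

**Step 0: a reduction.** Choose $Y_0\in\mathcal C_0$. Let $U$ be the smallest set of indices that contains $\min Y_0$ and has the following property: if $i\in U$, $i<i'$ and $v_{i'}\in N(v_i)$, then $i'\in U$.

Since the word is reduced, $Y_0\subseteq U$ and the subword indexed by $U$ is reduced. Also $Y\subseteq U$ implies $Y^v\subseteq U$. We may therefore pass to this subword and keep only the classes contained in $U$. Thus we may assume that the index $1$ is covered at time $0$, and that every index $i>1$ is preceded by an index whose type lies in $N(v_i)$.

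**Step 1: if $[1,p]$ is covered at time $t$, then no two of its elements are equivalent at time $t+(r+1)\ell$.**

Let $\delta_t$ be the least distance between distinct $t$-equivalent elements of $[1,p]$, or $+\infty$ if there are none. Since $2^\ell>n$, it suffices to prove that $\delta_{t+r+1}\ge2\delta_t$ and to iterate.

Put $t_c=t+r+1-c$. Let $J_0\subseteq[1,p]$ be an interval whose endpoints are distinct and $t_0$-equivalent, of type $u_0$. We construct intervals $J_1\supset\dots\supset J_{r+1}$ inside $J_0$, such that the endpoints of $J_c$ are distinct and $t_c$-equivalent, of some type $u_c$.

Given $J_{c-1}$, choose a type $u_c\in N(u_{c-1})$ that occurs in it. Let $Y\in\mathcal C_{t_c}$ have type $u_c$. By (b), the set $Y^{u_{c-1}}$ contains both endpoints of $J_{c-1}$ or neither. Hence
$$|Y\cap J_{c-1}|\text{ is even.}\tag{5}$$
All indices in $J_{c-1}$ are covered. So we can choose a shortest interval $J_c\subseteq J_{c-1}$ whose endpoints are distinct, $t_c$-equivalent and of type $u_c$. It lies in the interior of $J_{c-1}$.

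There are $1\le a<b\le r+1$ with $u_a=u_b$. The endpoints $i,i'$ of $J_b$ are not $t_a$-equivalent, by the minimality of $J_a$. By (5), $i$ is $t_a$-equivalent to some other index $i''\in J_{a-1}$, and necessarily $i''\ne i'$. By (a), the three indices $i,i',i''\in J_0$ are all $t$-equivalent. So $J_0$ has length at least $2\delta_t$, as required.

**Step 2: every index is covered at time $(r\ell+1)L$.**

Let $p_c$ be maximal such that $[1,p_c]$ is covered at time $cL$. Let $n_u(c)$ be the number of indices of type $u$ in $[1,p_c]$. Both are nondecreasing in $c$.

Suppose that $p_{c+1}<n$, and put $i=p_{c+1}+1$. Choose a type $u\in N(v_i)$ that occurs before $i$. The index $i$ is not covered at time $(c+1)L$. So by (b), every class of type $u$ at time $(c+1)L-1$ meets $[1,p_{c+1}]$ in an even number of indices. By Step 1, the indices of type $u$ in $[1,p_c]$ lie in distinct such classes. Therefore
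$$n_u(c+1)\ge\max\{1,\,2n_u(c)\}.$$
For a given $u$ this can happen for at most $\ell$ values of $c$, because $2^\ell>n$. Hence $p_{r\ell+1}=n$.

A final application of Step 1 shows that all classes at time $R$ are singletons. ∎

## 5. Long cancellations are unlikely

From now on, the values of $\sigma$ on nonempty keys are independent uniform random bits. Let $\mathcal F_m$ be the $\sigma$-algebra generated by the bits at keys of length at most $m$. Applying a move or its inverse to a vertex of length at most $m$ uses only these bits.

In this section $m$ is a multiple of 8 and $M=m/8$. The phrase "for large $m$" refers to a threshold that depends only on $r$. **In particular, the threshold does not depend on $k$.**

For a program $\pi$ with $|\pi|\le m^2$ and for $\alpha,\beta\in D^M$, define the event
$$E(\pi,\alpha,\beta)=\{\pi\text{ is an excursion of height greater than }2m,\text{ and }F_\pi(\alpha)=\beta\}.$$
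We first bound its probability when only polynomially many bits have been fixed.

**Lemma 5.1.** *For large $m$ the following holds. Let $P$ be a set of at most $m^7$ keys, each of length at most $2m$, which contains the empty keys and is closed under taking prefixes. Conditional on any values of $\sigma|_P$, each event $E(\pi,\alpha,\beta)$ has probability at most $2^{-3M/4}$.*

*Proof.* We reveal bits only when they are needed. First run $\pi$ on $o$. We may condition on an outcome in which $\pi$ is an excursion of height greater than $2m$. The keys $X_i^0$ are now known. Then compute the keys $X_i^1,X_i^2,\dots$ in stages, by (3) and (4).

Let $\mathcal G_j$ be the information available once the keys $X_i^j$ have been computed. The bits revealed by then are exactly those in
$$P_j=P\cup\{\text{proper prefixes of }X_1^j,\dots,X_n^j\}.$$
Each choice of a bit to reveal depends only on bits already revealed. So, given $\mathcal G_j$, the bits outside $P_j$ are independent and uniform.

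We use the convention that an empty key has last digit $0$ and is unchanged by deleting its last digit. Then $X_i^{j+1}$ always has last digit $\mathrm{pr}_{v_i}(d_i^j)$, and deleting that digit gives $X_i^j$.

**Class systems.** Let $\mathcal C^j$ consist of the nonempty sets $\{i:X_i^j=X\}$ with $X\notin P_j$.

By Lemma 3.1, applied at a highest peak, some key $X_i^0$ has length greater than $2m$. A longest key among the $X_i^0$ therefore lies outside $P_0$. So $\mathcal C^0\neq\emptyset$.

Deleting the last digit maps $P_{j+1}$ into $P_j$. Hence $X_i^j\notin P_j$ implies $X_i^{j+1}\notin P_{j+1}$. Also $X_i^{j+1}=X_{i'}^{j+1}$ implies $X_i^j=X_{i'}^j$. Thus every class of $\mathcal C^j$ is a union of classes of $\mathcal C^{l}$, for each $l\ge j$. This has the following consequence.

> $(*)$ Suppose that $Y\in\mathcal C^j$ has type $u$ and meets a set $J$ in an odd number of indices. Then for every $l\ge j$, the sum $\sum_{p\in J,\ v_p=u}\sigma(X_p^l)$ is uniform given $\mathcal G_l$.

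Indeed, some class of $\mathcal C^l$ inside $Y$ meets $J$ in an odd number of indices. Its unrevealed bit occurs an odd number of times in the sum.

**Resolving a stage.** Say that a stage $j'>j$ *resolves* $j$ if $Y^v$ is a union of classes of $\mathcal C^{j'}$ whenever $Y\in\mathcal C^j$ has type $u$ and $v\in N(u)$. We claim that
$$\Pr(j'\text{ does not resolve }j\mid\mathcal G_j)\le m^{12}\,2^{-(j'-j)}.\tag{6}$$

If $j'$ does not resolve $j$, then there are such $Y,u,v$ and an index $i\in Y^v$ for which one of the following holds.

1. $X_i^{j'}=X_{i'}^{j'}$ for some index $i'\notin Y^v$ of type $v$.
2. $X_i^{j'}=X$ for some $X\in P$.
3. $X_i^{j'}$ is obtained from some $X_{i'}^{j'}$ by deleting its last $c$ digits, where $1\le c\le2m^2$.

Here we used that all the keys $X_i^{j'}$ have length at most $m^2+M\le 2m^2$. Since $n\le m^2$, the number of choices of the data is at most $n^2(n+m^7+2m^2n)\le m^{12}$. Fix one choice, and consider each stage $l$ with $j\le l<j'$.

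In case 1, the $u$-coordinates of $d_i^l$ and $d_{i'}^l$ must agree. The class $Y$ has an odd number of elements between $i$ and $i'$. By (3) and $(*)$, agreement has probability $1/2$ given $\mathcal G_l$.

In cases 2 and 3, the key $X_i^{l+1}$ must equal a key determined by $\mathcal G_l$. In case 2 this is $X$ with its last $j'-l-1$ digits deleted. In case 3 it is $X_{i'}^l$ with its last $c-1$ digits deleted. So the $u$-coordinate of $d_i^l$ is prescribed by $\mathcal G_l$. The class $Y$ has an odd number of elements before $i$. By (3) and $(*)$, the prescribed value occurs with probability $1/2$ given $\mathcal G_l$.

Multiplying over $l$ and summing over the choices proves (6).

**Conclusion.** Take $R$ from Lemma 4.1 with $\ell=\lfloor2\log_2m\rfloor+1$, so that $R=O_r(\log^2m)$. Define stopping times as follows. Put $j_0=0$, and let $j_{t+1}$ be the first stage in $(j_t,M]$ that resolves $j_t$, or $M$ if there is none. On the event $j_t=a$ we have
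$$\Pr(j_{t+1}=b\mid\mathcal G_a)\le2m^{12}\,2^{-(b-a)}.$$
For $b\ge a+2$ this follows from (6) with $j'=b-1$, and otherwise it is trivial.

If $j_R<M$, then Lemma 4.1 applies to $\mathcal C^{j_0},\dots,\mathcal C^{j_R}$, so $\mathcal C^{j_R}$ contains a singleton. By $(*)$ with $J=[1,n]$, each equation $d_{n+1}^l=\beta_l$ with $j_R\le l<M$ then has probability at most $1/2$ given $\mathcal G_l$. So $E(\pi,\alpha,\beta)$ has probability at most $2^{-(M-j_R)}$ given $\mathcal G_{j_R}$. This bound also holds trivially if $j_R=M$.

Summing over the at most $M^R$ possible sequences $(j_1,\dots,j_R)$ gives
$$\Pr\big(E(\pi,\alpha,\beta)\big)\le(2m^{12}M)^R\,2^{-M}=2^{-M+O_r(\log^3m)}.$$
This is at most $2^{-3M/4}$ for large $m$. ∎

A moment argument now allows us to condition on all the short keys.

**Lemma 5.2.** *For large $m$ there is an event $G_m\in\mathcal F_{2m}$, of probability at least $1-2^{-m}$, on which*
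$$\Pr\big(E(\pi,\alpha,\beta)\mid\mathcal F_{2m}\big)\le2^{-M/2}$$
*holds simultaneously for all programs with $|\pi|\le m^2$ and all $\alpha,\beta\in D^M$.*

*Proof.* Fix $E=E(\pi,\alpha,\beta)$ and put $\zeta=\Pr(E\mid\mathcal F_{2m})$. Take $m^2$ copies of $\sigma$ that agree on keys of length at most $2m$ and are independent on longer keys. Then $\mathbb E[\zeta^{m^2}]$ is the probability that $E$ holds for every copy.

Test the copies in turn, revealing bits as in Lemma 5.1. Each test reveals bits at a prefix-closed set of at most $2m^4$ keys. Given the earlier tests, the next copy is distributed as $\sigma$ conditioned on its values at the previously revealed keys of length at most $2m$. Including the empty keys, there are at most $r+2m^6\le m^7$ of these. So Lemma 5.1 gives
$$\mathbb E[\zeta^{m^2}]\le2^{-3Mm^2/4}.$$
By Markov's inequality, $\Pr(\zeta>2^{-M/2})\le2^{-m^3/32}$. There are at most $(2r+1)^{m^2}2^{2rM}$ triples $(\pi,\alpha,\beta)$, so a union bound finishes the proof. ∎

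Call a program *$m$-sparse* if it is an excursion of height exactly $4m$, has at most $m^2$ moves, and has at most seven mountains of height $m$. Whether a given program is $m$-sparse is an $\mathcal F_{4m}$-measurable event.

**Lemma 5.3.** *For large $m$, on the event $G_m$, every program $\pi$ satisfies*
$$\Pr(\pi\text{ is }m\text{-sparse}\mid\mathcal F_{2m})\le2^{-m/20}.$$

*Proof.* We may assume $|\pi|\le m^2$. Suppose that $\pi$ is $m$-sparse, and choose a time at which $H=4m$. Consider the eight nested mountains around this time whose endpoints are at levels $0,M,\dots,7M$. Each contains between one and seven mountains of height $m$. So two consecutive ones,
$$[t_1,t_4]\supset[t_2,t_3],$$
contain the same mountains of height $m$. Let their endpoints be at levels $h$ and $h+M$ respectively.

On $[t_1,t_2]\cup[t_3,t_4]$ we have $H<h+M+m$, since otherwise one of these two intervals would contain a further mountain of height $m$. The subprogram $\pi'$ on $[t_2,t_3]$ is an excursion of height at least $4m-7M>2m$.

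Let $y$ be the image of $o$ under the moves from time $t_1$ to time $t_2$. Let $z$ be the preimage of $o$ under the moves from time $t_3-1$ to time $t_4$. By (2), computing $y$ forwards and $z$ backwards involves only vertices of length at most $2m$.

We have $|y|=M$, and the next move lengthens $y$, so $y\in\Omega^M$. The vertex $z$ is the image of $y$ just before the last move of $\pi'$. Hence $z=\infty y'$ with $y'\in\Omega^M$, and the event $E(\pi',\bar y,\overline{y'})$ holds.

Now fix any quadruple $t_1<t_2<t_3<t_4$. Then $\mathcal F_{2m}$ determines whether the two computations stay at length at most $2m$ and produce vertices $y,z$ of the stated form. When they do, it also determines $y$ and $z$. Lemma 5.2 and a union bound over quadruples bound the conditional probability by $(m^2+1)^4\,2^{-m/16}$. This is at most $2^{-m/20}$ for large $m$. ∎

## 6. Summing over all scales

We now prove Proposition 2.2. Fix $\eta>0$, and assume $k\ge(2\log_2r)/\eta$.

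A program of length $\ell$ is determined by the number of its initial $\mathsf b$-moves and by the letters of the blocks that it meets. It meets at most $\ell/k+2$ blocks. So, summing over all programs including the empty one,
$$\sum_\pi2^{-\eta|\pi|}\le\sum_{\ell\ge0}(\ell+1)r^{\ell/k+2}2^{-\eta\ell}\le A,\qquad\text{where } A=r^2\sum_{\ell\ge0}(\ell+1)2^{-\eta\ell/2}.$$
The constant $A$ does not depend on $k$.

Let $m_0$ be a multiple of 8 and put $m_j=4^jm_0$. Let $B_j(\pi)$ be the maximum number of pairwise non-overlapping occurrences of $m_j$-sparse programs in $\pi$. Put
$$\Psi_j(\pi)=\sum_{i<j}m_iB_i(\pi),\qquad\Psi(\pi)=\sum_{i\geq 0}m_iB_i(\pi).$$

**Lemma 6.1.** *If $m_0$ is large enough in terms of $r$ and $\eta$, then with positive probability every program satisfies*
$$\Psi(\pi)\le160\big(\eta|\pi|+\log_2(2A)\big).$$

*Proof.* Define
$$Z_j=\sum_\pi2^{\Psi_j(\pi)/160-\eta|\pi|},$$
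and let $Z_j'$ be the same sum restricted to $m_j$-sparse programs. Then $Z_0\le A$.

Each $\Psi_j(\pi)$ is $\mathcal F_{m_j}$-measurable. So on $G_{m_j}$, Lemma 5.3 gives
$$\mathbb E[Z_j'\mid\mathcal F_{2m_j}]\le2^{-m_j/20}Z_j .$$
By Markov's inequality, the bound
$$Z_j'\le2^{-m_j/40}Z_j\tag{7}$$
fails with probability at most $2^{-m_j}+2^{-m_j/40}$. For large $m_0$, therefore, (7) holds for all $j$ with positive probability. Assume that it does.

Cutting a program in two destroys at most one member of a non-overlapping family of subprograms. Since $\sum_{i<j}m_i\le m_j/3$, it follows that
$$\Psi_j(\pi\pi')\le\Psi_j(\pi)+\Psi_j(\pi')+m_j/3$$
whenever $\pi\pi'$ is a program.

If $B_j(\pi)=b$, write $\pi=\pi_0\pi_1\cdots\pi_{2b}$, where the odd-numbered pieces are $m_j$-sparse and the others may be empty. Then
$$\Psi_{j+1}(\pi)=\Psi_j(\pi)+bm_j\le\sum_{i=0}^{2b}\Psi_j(\pi_i)+2bm_j.$$
The pieces determine $\pi$. Summing over them and using (7), we obtain
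$$Z_{j+1}\le\sum_{b\ge0}Z_j^{b+1}\big(2^{m_j/80}Z_j'\big)^b\le Z_j\sum_{b\ge0}\big(2^{-m_j/80}Z_j^2\big)^b.$$

Take $m_0$ so large that $4A^2\sum_j2^{-m_j/80}\le1/2$. Induction on $j$ then gives
$$Z_j\le A\prod_{i<j}\big(1-4A^22^{-m_i/80}\big)^{-1}\le2A.$$
In particular every term of $Z_j$ is at most $2A$. Taking logarithms and letting $j\to\infty$ proves the lemma. ∎

*Proof of Proposition 2.2.* Fix $\sigma$ satisfying the conclusion of Lemma 6.1. Let $w$ be a reduced word of length $n\ge1$, and let $\pi$ be its expansion. Then $|\pi|=(k+1)n\le2kn$.

Let $\nu_h$ be the number of mountains of height $h$ in $\pi$. The sequence $\nu_h$ is nonincreasing. Each mountain of height one begins with a peak, so $\nu_1\le n$ by Lemma 3.1. There are $k|w|_I$ up-steps and down-steps in total, and the down-steps correspond bijectively to the mountains. Hence
$$k|w|_I-d_T(o,\rho(w)o)=2\sum_{h\ge1}\nu_h\le2m_0n+6V,\qquad\text{where }V=\sum_{j\ge0}m_j\nu_{m_j}.\tag{8}$$

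A mountain of height $m_{j+1}$ contains at least eight mountains of height $m_j$, or has more than $m_j^2$ moves, or is $m_j$-sparse. Therefore
$$\nu_{m_{j+1}}\le\frac{\nu_{m_j}}8+\frac{|\pi|}{m_j^2}+B_j(\pi).$$
Multiply by $m_{j+1}=4m_j$ and sum over $j$. This gives
$$V\le m_0n+\frac V2+\frac{16|\pi|}{3m_0}+4\Psi(\pi).$$
Since $V$ is finite, $V\le2m_0n+11|\pi|/m_0+8\Psi(\pi)$. Substituting in (8) and applying Lemma 6.1, we get
$$\frac{k|w|_I-d_T(o,\rho(w)o)}{kn}\le\frac{14m_0}{k}+\frac{132}{m_0}+7680\left(2\eta+\frac{\log_2(2A)}{k}\right).$$

Given $\varepsilon$, first choose $\eta$ small, which fixes $A$. Then choose $m_0$ large. Neither choice depends on $k$. For all sufficiently large $k$ the right side is then at most $\varepsilon$, for every $w$. This proves Proposition 2.2, and with it Theorems D and A and Corollaries B and C. ∎
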